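# Equidistribution of small points is decided at one Archimedean place

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ballaÿ and Sombra gave a sufficient condition for the equidistribution of small points on a projective variety over a number field, and asked whether it is necessary. We prove that it is, in every dimension and with no semipositivity assumption. If the condition fails, then at every Archimedean place the small points have uncountably many pairwise singular limit measures. Consequently, equidistribution at one Archimedean place implies equidistribution at all places and the convergence of all heights. Equidistribution also passes to finite covers and products, and it holds at all places for a generic choice of one Archimedean Green function.

## 1. Introduction

Let $X$ be a normal projective variety of dimension $d\ge1$ over a number field $K$. Let $\overline D$ be an adelic $\mathbb R$-divisor on $X$, with continuous Green functions $g_{\overline D,v}$, whose geometric divisor $D$ is big. We use the conventions of [BS], and write $\operatorname{ess}$ and $\operatorname{abs}$ for the essential and absolute minima of a height.

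A sequence $(x_\ell)$ in $X(\overline K)$ is *generic* if it eventually leaves every proper closed subset. It is *small* if $h_{\overline D}(x_\ell)\to\operatorname{ess}(\overline D)$. A *limit measure* at a place $v$ is a measure on $X_v:=X_v^{\rm an}$ that is the weak limit of the uniform probability measures on the Galois orbits of a small generic sequence. We say that $\overline D$ *equidistributes at $v$* if the Galois orbits of all small generic sequences converge to the same measure on $X_v$.

A *semipositive approximation* of $\overline D$ is a semipositive adelic $\mathbb R$-divisor $\overline Q$ on a normal modification $\phi:X'\to X$, with $Q$ big and $\phi^*\overline D-\overline Q$ pseudo-effective. For big $P,A$, let $r(P;A)=\sup\{\lambda: P-\lambda A\text{ is big}\}$. Put
$$
\kappa(\overline D)=\inf_{(\phi,\overline Q)}\frac{\operatorname{ess}(\overline D)-\operatorname{abs}(\overline Q)}{r(Q;\phi^*D)}\ \ge 0,
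$$
where the infimum runs over all semipositive approximations.

### Previous results

The main theorem of [BS] is the following.

**Theorem (Ballaÿ–Sombra [BS, Theorems 2 and 6.9]).** *If $\kappa(\overline D)=0$, then $\operatorname{ess}$ is differentiable at $\overline D$, and $\overline D$ equidistributes at every place.*

It contains the equidistribution theorems of Szpiro–Ullmo–Zhang [SUZ], Yuan [Y1], Chen [C2] and Kühne [K]. Ballaÿ and Sombra ask whether differentiability implies $\kappa(\overline D)=0$ and, "more optimistically", whether equidistribution at every place does [BS, Question 6.21 and Lemma 6.18].

The known converses need extra hypotheses.

* Burgos Gil, Philippon, Rivera-Letelier and Sombra [BPRS] characterized equidistribution at all places when $\overline D$ is toric and semipositive.
* More generally, [BS, Proposition 7.17] answers both questions when there is a semipositive $\overline D'$ over $D$ with $\overline D'-\overline D$ pseudo-effective and $\operatorname{ess}(\overline D')=\operatorname{abs}(\overline D')=\operatorname{ess}(\overline D)$. It rests on a variant [BS, Lemma 7.18] that assumes the derivative of $\operatorname{ess}$ vanishes in a suitable nef direction.

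Other recent work describes the possible limits of Galois orbits by linear inequalities [S, BMQS, QYa], or proves equidistribution for further heights on semiabelian varieties [X]. To my knowledge the question has remained open, even for $X=\mathbb P^1$.

### New results

**Theorem A.** *Let $\overline D$ be an adelic $\mathbb R$-divisor on $X$ with $D$ big, and let $v$ be an Archimedean place. The following are equivalent.*

1. *$\kappa(\overline D)=0$.*
2. *The function $\operatorname{ess}$ is differentiable at $\overline D$. Equivalently, $h_{\overline E}(x_\ell)$ converges for every adelic $\mathbb R$-divisor $\overline E$ and every small generic sequence $(x_\ell)$.*
3. *$\overline D$ equidistributes at every place.*
4. *$\overline D$ equidistributes at $v$.*
5. *There is a probability measure $\sigma$ on $X_v$ such that no limit measure at $v$ is singular with respect to $\sigma$.*

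*If these conditions fail, there are uncountably many pairwise singular limit measures at $v$.*

The implications (1)⇒(2)⇒(3) are in [BS], and (3)⇒(4)⇒(5) are trivial. The new implication is (5)⇒(1). It answers both forms of the question, under a much weaker hypothesis than either. The place $v$ must be Archimedean (Example 7.1).

We say that $\overline D$ *equidistributes* if it satisfies these conditions. For Archimedean $v$, let $G_v=\operatorname{Gal}(\overline K_v/K_v)$. Let $\mathcal C$ be the Banach space of $G_v$-invariant continuous real functions on $X_v$, with the supremum norm. For $\varphi\in\mathcal C$, let $[\varphi]$ be the zero divisor with Green function $\varphi$ at $v$ and $0$ elsewhere.

**Corollary B.** *For every $\overline D$ with $D$ big, the set of $\varphi\in\mathcal C$ for which $\overline D+[\varphi]$ satisfies (1)–(5) contains a dense $G_\delta$ subset of $\mathcal C$.*

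**Corollary C.**

* (i) *Let $\pi:X'\to X$ be a dominant generically finite morphism of normal projective varieties over $K$. Then $\pi^*\overline D$ equidistributes if and only if $\overline D$ does.*
* (ii) *For $i=1,2$, let $(X_i,\overline D_i)$ be as above, with $X_i$ geometrically integral. Then $p_1^*\overline D_1+p_2^*\overline D_2$ equidistributes on $X_1\times X_2$ if and only if both $\overline D_i$ do.*
* (iii) *A toric $\overline D$ with $D$ big, semipositive or not, equidistributes at a given Archimedean place if and only if its global roof function is wide in the sense of [BS].*

### Idea of the proof

Suppose $\kappa(\overline D)>0$. Suitably rescaled Fujita approximations then converge to a nonzero closed positive current $T$ of bidimension $(1,1)$. They also give a measure $\mu$ that has finite energy for the Dirichlet form of $T$ (§3).

If every limit measure gave substantial mass to a set, quotients of small sections would produce a function of bounded energy that is $\mu$-essentially supported on that set and has substantial integral (§4). This is impossible for a random union of very small cells (§§5–6). Iterating gives a singular limit measure.

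The variational principle goes back to [SUZ]. The comparison of nef divisors with Fujita approximations in §3 follows [BS, Lemma 6.20]. Dirichlet forms of positive currents are classical [FO], and the integrations by parts in §5 are of Chern–Levine–Nirenberg type.

## 2. Tools

Fix an Archimedean place $v$, and put $n_v=[K_v:\mathbb R]/[K:\mathbb Q]$. Let $[\infty]$ be the zero divisor with Green function $1$ at the Archimedean places and $0$ elsewhere. Its height is constantly $1$. We write $\mu(f)=\int f\,d\mu$ and normalize $dd^c=\frac i\pi\partial\bar\partial$.

A *model* is a smooth projective $K$-variety $Y$ with a birational morphism to $X$. Any finitely many modifications of $X$ are dominated by a model. We omit pullbacks to models from the notation, since they preserve minima, volumes and intersection numbers.

We write $\overline E\le\overline E'$ if $\overline E'-\overline E$ is pseudo-effective. *Nef* means semipositive with nonnegative height, and *DSP* means a difference of semipositive divisors. We use the following known facts.

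**(F1) Positivity and the essential minimum** ([B, QYi, S]; see [BS, §4.3, Lemma 4.18, Theorem 4.19, Remark 4.20]). Let $E$ be big. Then $\operatorname{ess}(\overline E)$ is finite. The divisor $\overline E$ is big if and only if $\operatorname{ess}(\overline E)>0$, and pseudo-effective if and only if $\operatorname{ess}(\overline E)\ge0$. If $\overline E'\le\overline E$, then $\operatorname{ess}(\overline E')\le\operatorname{ess}(\overline E)$.

If $\overline E$ is big, then $E$ is big and $\overline E+\frac1m\widehat{\operatorname{div}}F$ is effective for some $m\ge1$ and $F\in K(X)^\times$. Effective divisors and nef divisors are pseudo-effective. Pseudo-effective divisors are the limits of big ones, so they are preserved by dominant pullback.

In particular, for any $\overline E$ on $X$ or on a model,
$$
\varepsilon\overline E\le\overline D+t[\infty]\quad\text{for some }\varepsilon,t>0. \tag{2.1}
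$$
Indeed, choose $\varepsilon$ with $D-\varepsilon E$ big, and then take $t$ large.

**(F2) Intersection numbers** [BS, §4.2, Lemma 4.15]. The product of $d$ nef adelic $\mathbb R$-divisors and a pseudo-effective one is nonnegative. For DSP divisors $\overline E_i$ we have $(\overline E_1\cdots\overline E_d\cdot[\infty])=(E_1\cdots E_d)$ and
$$
(\overline E_1\cdots\overline E_d\cdot[\varphi])=n_v\int\varphi\,c_1(\overline E_{1,v})\wedge\dots\wedge c_1(\overline E_{d,v}).
$$

**(F3) The inequalities of Zhang, Yuan and Siu** ([Z, Y1]; see [BS, Theorems 4.8, 4.10, 4.21, Lemma 3.3]). Let $\overline P,\overline N$ be nef. Then $\widehat{\operatorname{vol}}(\overline P)=(\overline P^{d+1})$, and the following hold.

* If $P$ is big, then $(\overline P^{d+1})\le(d+1)(P^d)\operatorname{ess}(\overline P)$.
* If $(\overline P^{d+1})>(d+1)(\overline P^d\cdot\overline N)$, then $\overline P-\overline N$ is big.
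* If $P,N$ are big, then $r(P;N)\ge (P^d)/\big(d\,(P^{d-1}\cdot N)\big)$.

**(F4) Fujita approximation and orthogonality** ([C1, Y2, C2]; see [BS, Theorem 4.9, Proposition 5.6]). If $\overline B$ is big, there are nef divisors $\overline P\le\overline B$ on models for which $(\overline P^{d+1})$ and $(\overline P^d\cdot\overline B)$ are both arbitrarily close to $\widehat{\operatorname{vol}}(\overline B)$. In particular, one can take $\overline P$ big with $(\overline P^d\cdot\overline B)\le2(\overline P^{d+1})$.

**(F5) The Hodge index inequality** [YZ]. If $\overline P$ is nef and big, $\overline E$ is DSP, and $(P^{d-1}\cdot E)=0$, then $(\overline P^{d-1}\cdot\overline E^2)\le0$.

Here is a derivation that covers $\mathbb R$-divisors. Adding a multiple of $[\infty]$ to $\overline E$ does not change $(\overline P^{d-1}\cdot\overline E^2)$, so assume $(\overline P^d\cdot\overline E)=0$. Write $\overline E=\overline N_1-\overline N_2$ with $\overline N_i$ nef [BS, Lemma 4.16], and put $\overline L=\overline P+\varepsilon(\overline N_1+\overline N_2)$. Then $\overline L+t\overline E$ is nef for $|t|\le\varepsilon$. The concavity of $\widehat{\operatorname{vol}}{}^{1/(d+1)}$ [M, Theorem 5.3.1] gives
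$$
(\overline L^{d+1})(\overline L^{d-1}\cdot\overline E^2)\le(\overline L^d\cdot\overline E)^2.
$$
Now let $\varepsilon\to0$.

**(F6) The variational principle** [BS, Lemma 6.2]. Let $\mathcal L$ be the set of limit measures of $\overline D$ at $v$. For $\varphi\in\mathcal C$, the minimum
$$
c(\varphi):=\min_{\nu\in\mathcal L}\nu(\varphi)
$$
is attained. The concave function $s\mapsto\operatorname{ess}(\overline D+s[\varphi])$ has right derivative $n_vc(\varphi)$ at $0$. (The cited lemma is stated for sequences; pass to weakly convergent subsequences.)

The function $c$ is monotone and $1$-Lipschitz, and it commutes with adding constants.

**Standing assumptions in §§3–6.** We assume $\kappa:=\kappa(\overline D)>0$. After adding a multiple of $[\infty]$, we also assume $\operatorname{ess}(\overline D)=0$. Thus $\overline D\ge0$.

## 3. A measure and a current

Let $\mathcal A$ be the algebra of $G_v$-invariant smooth real functions on the manifolds $Y_v$, where $Y$ ranges over all models and functions are identified with their pullbacks. For $f\in\mathcal A$, the divisor $[f]$ is DSP.

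By a *current on the models* we mean a family $T=(T_Y)$ of closed positive currents of bidimension $(1,1)$ on the $Y_v$, compatible with pushforward. Then $T(\alpha)$ is defined for every smooth $2$-form $\alpha$ on a model. We write $T\cdot N$ for the pairing with the Chern class of an $\mathbb R$-divisor $N$. The formula
$$
\mathcal E(f,g)=T(df\wedge d^cg)=-T(f\,dd^cg)
$$
defines a symmetric positive semidefinite form on $\mathcal A$. Put $\mathcal E(f)=\mathcal E(f,f)$.

Fix a projective embedding of $X$. Let $\overline A$ be a multiple of the hyperplane divisor, with Fubini–Study metrics at the Archimedean places and the standard metrics elsewhere, such that $A-D$ is big. It is nef, and $\omega=c_1(\overline A_v)$ is smooth on every model.

**Proposition 3.1.** *Let $\psi\in\mathcal C$ with $c(\psi)>0$. There are a probability measure $\mu$ on $X_v$, a current $T$ on the models, and constants $b,C>0$ with the following properties.*

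* (a) *$\mu(\psi)\le(2d+2)c(\psi)$, and $\mu$ gives no mass to proper Zariski closed subsets of $X$. In particular, elements of $\mathcal A$ are defined $\mu$-almost everywhere.*
* (b) *Suppose $\varphi\in\mathcal C$ and $\overline D+[\varphi]+\frac1m\widehat{\operatorname{div}}F$ is effective. Then $U=\frac1m\log|F|_v-g_{\overline D,v}$ is $\mu$-integrable, $U\le\varphi$, and $\mu(U)\ge0$.*
* (c) *If $\overline N$ is nef on a model, $t>0$, and $\overline N\le\overline D+t[\infty]$, then $T\cdot N\le Ct$.*
* (d) *$|\mu(f)-b\,T(f\omega)|\le C\,\mathcal E(f)^{1/2}$ for all $f\in\mathcal A$.*

*Proof.* By (F6), choose $s>0$ with $e:=\operatorname{ess}(\overline D+s[\psi])>0$. Put $\overline B_n=\overline D+\frac sn[\psi]$. By concavity,
$$
0<\operatorname{ess}(\overline B_n)\le \tfrac sn\, n_vc(\psi).
$$
By (F1) and (F4), there is a nef and big $\overline P_n\le\overline B_n$ on a model with $(\overline P_n^d\cdot\overline B_n)\le2(\overline P_n^{d+1})$. Define
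$$
\Omega_n(\overline E)=\frac{(\overline P_n^d\cdot\overline E)}{(P_n^d)},\qquad
\mu_n=\frac{c_1(\overline P_{n,v})^{d}}{(P_n^d)},\qquad
T_n=\frac{c_1(\overline P_{n,v})^{d-1}}{n\,(P_n^d)} .
$$
The last two are Bedford–Taylor products with continuous potentials. Pulling $\overline P_n$ back to a common model and pushing the products forward defines $\mu_n$ and $T_n$ compatibly on all models. By (F2), $\Omega_n$ is nonnegative on pseudo-effective divisors, $\Omega_n([\infty])=1$, and $\Omega_n([\varphi])=n_v\mu_n(\varphi)$. It also vanishes on principal divisors.

Fix a nonprincipal ultrafilter on $\mathbb N$. All limits in $n$ below are taken along it.

*Step 1: the measure.* By Zhang's inequality and (F1),
$$
\Omega_n(\overline D)+\tfrac sn n_v\mu_n(\psi)=\Omega_n(\overline B_n)\le(2d+2)\operatorname{ess}(\overline P_n)\le(2d+2)\tfrac sn n_vc(\psi).
$$
Since $\Omega_n(\overline D)\ge0$, we get $\mu_n(\psi)\le(2d+2)c(\psi)$ and $\Omega_n(\overline D)=O(1/n)$. By (2.1) applied to $\pm\overline E$, the sequence $\Omega_n(\overline E)$ is bounded for every $\overline E$. Let $\mu=\lim\mu_n$ on $X_v$.

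Let $\overline E$ be effective on $X$, and put $g=g_{\overline E,v}$. The function $e^{-g}$ extends continuously to $X_v$ [BS, §4.3]. So for $k>0$ we have $\min(g,k)\in\mathcal C$, and $\overline E-[\min(g,k)]$ is effective. Apply $\Omega_n$, take the limit in $n$, and then let $k\to\infty$. This gives
$$
n_v\,\mu(g_{\overline E,v})\le\lim\Omega_n(\overline E)<\infty. \tag{3.1}
$$
Every proper closed subset of $X$ lies in the support of an effective adelic Cartier divisor, whose Green function is $+\infty$ there. This proves (a). It also shows that $\mu$ has a unique lift to each model, so $\mu(f)=\lim\mu_n(f)$ for $f\in\mathcal A$.

For the effective divisor in (b), the Green function at $v$ is $\varphi-U\ge0$, and $\lim\Omega_n(\overline E)=n_v\mu(\varphi)$. Thus (3.1) proves (b).

*Step 2: the current.* Let $\overline N,t$ be as in (c), and let $n\ge\max(2,2e/t)$. Since $\overline D\ge0$ and $\overline B_1\ge e[\infty]$,
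$$
\overline B_n=\tfrac1n\overline B_1+(1-\tfrac1n)\overline D\ \ge\ \tfrac e{nt}\big(\overline D+t[\infty]\big)\ \ge\ \tfrac e{nt}\overline N=:\overline N'.
$$
Hence $(\overline P_n^d\cdot\overline N')\le2(\overline P_n^{d+1})$. By Yuan's inequality, $(2d+3)\overline P_n-\overline N'$ is big, and so is its geometric divisor. Intersecting the latter with $P_n^{d-1}$ gives
$$
T_n\cdot N=\frac{(P_n^{d-1}\cdot N)}{n\,(P_n^d)}\le\frac{(2d+3)\,t}{e}. \tag{3.2}
$$
On each model, apply (2.1) to a nef adelic divisor with ample geometric divisor. Then (3.2) shows that the masses of the $T_n$ on that model are bounded. So $T=\lim T_n$ exists as a current on the models, and it satisfies (c).

*Step 3: the energy estimate.* Put $a_n=T_n\cdot A$, a bounded sequence. The divisor $\overline Q_n=\overline P_n-\frac sn\|\psi\|[\infty]$ is a semipositive approximation of $\overline D$. It satisfies
$$
\operatorname{abs}(\overline Q_n)\ge-\tfrac sn\|\psi\|,\qquad r(Q_n;D)\ge r(P_n;A)\ge\frac1{d\,n\,a_n}.
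$$
Therefore $\kappa\le d\,s\|\psi\|\,a_n$, and $a_n$ is bounded away from $0$. This is the only use of the hypothesis $\kappa>0$.

Let $f\in\mathcal A$. On a model carrying $f$ and $\overline P_n$, put
$$
q(\overline E,\overline E')=-\frac{(\overline P_n^{d-1}\cdot\overline E\cdot\overline E')}{n\,(P_n^d)}.
$$
By (F5), $q$ is positive semidefinite on the space of DSP divisors $\overline E$ with $(P_n^{d-1}\cdot E)=0$. This space contains $[f]$ and $\overline W=n\overline P_n-a_n^{-1}\overline A$. Since $(\overline P_n^{d+1})$ and $(\overline P_n^{d-1}\cdot\overline A^2)$ are nonnegative,
$$
q(\overline W,\overline W)\le2\,\Omega_n(\overline A)/a_n,
$$
which is bounded independently of $n$. By (F2),
$$
q([f],[f])=n_vT_n(df\wedge d^cf),\qquad q(\overline W,[f])=-n_v\big(\mu_n(f)-a_n^{-1}T_n(f\omega)\big).
$$
Apply the Cauchy–Schwarz inequality for $q$ and pass to the limit. This gives (d) with $b=1/\lim a_n$. ∎

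## 4. Functions of bounded energy

Call $\psi\in\mathcal C$ *smooth* if it is the restriction of a smooth function on the ambient projective space. Such functions lie in $\mathcal A$, and they are dense in $\mathcal C$. In this section and the next, fix a smooth $\psi$ with $c(\psi)>0$, and take $\mu,T,b,C$ from Proposition 3.1.

**Lemma 4.1.** *There is a constant $C_1$ with the following property. For every $\varphi\in\mathcal C$ with $0\le\varphi\le1$ and every $\tau\in(0,1)$, there is $w\in\mathcal A$ with $0\le w\le1$ and*
$$
\mathcal E(w)\le C_1,\qquad \mu\big((w-\varphi)^+\big)\le2\tau,\qquad \mu(w)\ge c(\psi+\varphi)-\mu(\psi)-4\tau .
$$

The point is that $C_1$ depends neither on $\tau$ nor on how fast $\varphi$ oscillates.

*Proof.* Put $R=\|\psi\|+2$ and $\alpha=c(\psi+\varphi)-\tau$, so that $-1<\alpha\le R-1$. Let
$$
\varphi_0=\tau,\qquad\varphi_1=\psi+\varphi-\alpha.
$$
Then $\varphi_i\le R$ and $c(\varphi_i)=\tau>0$ for $i=0,1$. By (F6) and (F1), both divisors $\overline D+\lambda[\varphi_i]$ are big for some small $\lambda>0$. Choose $m\ge1$ and $F_0,F_1\in K(X)^\times$ such that
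$$
\overline D+\lambda[\varphi_i]+\tfrac1m\widehat{\operatorname{div}}F_i\quad\text{is effective for }i=0,1. \tag{4.1}
$$
Put $u_i=\lambda^{-1}(\frac1m\log|F_i|_v-g_{\overline D,v})$. By Proposition 3.1(b), $u_i\le\varphi_i$ and $\mu(u_i)\ge0$. In particular $\mu(u_0^-)\le\mu(u_0^+)\le\tau$. Set
$$
F=F_1/F_0,\qquad u=u_1-u_0=\frac{\log|F|_v}{m\lambda},\qquad y=u-\psi+\alpha .
$$
Since $y-\varphi=(u_1-\varphi_1)-u_0\le-u_0$ and $\mu(u)\ge-\tau$, we obtain
$$
\mu\big((y-\varphi)^+\big)\le\tau,\qquad\mu(y)\ge c(\psi+\varphi)-\mu(\psi)-2\tau. \tag{4.2}
$$

Mollify $x\mapsto\min(1,x^+)$ to get a smooth $\beta:\mathbb R\to[0,1]$ within $\tau$ of it, with $0\le\beta'\le1$ and $\beta'=0$ outside $[-1,2]$. Put $w=\beta(y)$. Let $Y$ be a model on which $F$ is a morphism to $\mathbb P^1$. The function $w$ is locally constant near $F^{-1}\{0,\infty\}$, so it is smooth on $Y_v$ and lies in $\mathcal A$. As $0\le\varphi\le1$,
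$$
(w-\varphi)^+\le(y-\varphi)^++\tau,\qquad w\ge y-(y-\varphi)^+-\tau.
$$
With (4.2), these give the two integral estimates.

It remains to bound the energy. Fix a smooth compactly supported $\gamma\ge0$ on $\mathbb R$ that equals $1$ on $[-2R,2R]$. Where $\beta'(y)\ne0$ we have $|u|\le2R$. Hence
$$
dw\wedge d^cw\le2\gamma(u)\,du\wedge d^cu+2\,d\psi\wedge d^c\psi .
$$
The form $\gamma(u)\,du\wedge d^cu$ is the pullback by $F$ of a smooth $2$-form on $\mathbb P^1(\mathbb C)$. In polar coordinates, the mass of that form is $(m\lambda)^{-1}\int_{\mathbb R}\gamma$. Since $T$ is closed,
$$
T\big(\gamma(u)\,du\wedge d^cu\big)=\frac{T\cdot F^*\mathcal O(1)}{m\lambda}\int_{\mathbb R}\gamma. \tag{4.3}
$$

Let $\overline H$ be the point at infinity of $\mathbb P^1$ with the Green functions $\log\max(1,|z|)$. Put $\overline N=\frac1m(F^*\overline H-\widehat{\operatorname{div}}F_0)$, which is nef. Its Green function at each place is $\frac1m\log\max(|F_0|,|F_1|)$. Its geometric divisor is the coefficientwise maximum of the two divisors $-\frac1m\operatorname{div}F_i$.

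By (4.1) and $\varphi_i\le R$, the divisor $\overline D+\lambda R[\infty]-\overline N$ is effective. Proposition 3.1(c) now gives $T\cdot F^*\mathcal O(1)\le Cm\lambda R$. By (4.3), we can take $C_1=2CR\int\gamma+2\mathcal E(\psi)$. ∎

## 5. Localization

**Lemma 5.1.** *For every $\eta>0$ there is a partition of $X_v$ into finitely many $G_v$-stable Borel sets $S_1,\dots,S_k$ with the following property. If $f_1,\dots,f_k\in\mathcal A$ satisfy $\sum f_j^2\le1$ and $\sum\mathcal E(f_j)\le C_1$, then*
$$
\sum_{j=1}^k\int_{S_j}f_j^2\,d\mu\le\eta .
$$

*Proof.* *Step 1: improving the energy estimate.* Let $\varepsilon>0$. By Proposition 3.1(d), the functional $f\mapsto\mu(f)-bT(f\omega)$ is represented by a vector in the Hilbert space obtained by separating and completing $(\mathcal A,\mathcal E)$. Approximating this vector, we find $g\in\mathcal A$ with
$$
|\mu(f)-bT(f\omega)-\mathcal E(f,g)|\le\varepsilon\,\mathcal E(f)^{1/2}\qquad(f\in\mathcal A).
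$$
Let $Y$ be a model carrying $g$. Choose a Kähler form $\theta$ on $Y_v$ with $T(\theta)\le1$, and $L>0$ with $b\omega-dd^cg\le L\theta$. Then
$$
\mu(f)\le L\,T(f\theta)+\varepsilon\,\mathcal E(f)^{1/2}\qquad(f\in\mathcal A,\ f\ge0). \tag{5.1}
$$
Here and below, forms on $Y_v$ are pulled back to any higher model that is needed. Pullback preserves inequalities between $(1,1)$-forms.

*Step 2: cutoff functions.* Let $\delta>0$, and let $o\subset Y_v$ be a $G_v$-orbit, which has one or two points. Near each point of $o$, put $\varrho=|z|^2$ in holomorphic coordinates centered at that point. After scaling the coordinates, there is a $G_v$-stable neighborhood $V$ of $o$ on which $dd^c\varrho\ge\theta$ and $\varrho\le\delta$. On $V$ we also have $d\varrho\wedge d^c\varrho\le\delta\,dd^c\varrho$.

Cut off $\log\varrho$ near $o$ and average over $G_v$. This gives an invariant function $\ell\le0$ with compact support in $V$. It is smooth off $o$, plurisubharmonic near $o$, and tends to $-\infty$ at $o$. So $dd^c\ell$ is bounded below off $o$ by a multiple of $-\theta$.

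Let $\zeta$ be a smooth convex nondecreasing function on $\mathbb R$ that vanishes near $-\infty$ and has $\zeta(0)=1$. For small $t>0$, the function $p=\zeta(t\ell)$ is smooth and satisfies $0\le p\le1$ and $dd^cp\ge-\theta$. Thus $\chi=1-p\in\mathcal A$ equals $1$ near $o$ and has compact support in $V$.

We claim that for every $f\in\mathcal A$, the function $h=f\chi$ satisfies
$$
\mathcal E(h)\le10\,\mathcal E(f)+4\,T(f^2\theta),\qquad T(h^2\theta)\le4\delta\,\mathcal E(h). \tag{5.2}
$$

For the first inequality, put $J=T(f^2dp\wedge d^cp)$. Since $T$ vanishes on $d(f^2p\,d^cp)$, Cauchy–Schwarz gives
$$
J=-2T(fp\,df\wedge d^cp)-T(f^2p\,dd^cp)\le2\mathcal E(f)^{1/2}J^{1/2}+T(f^2\theta).
$$
Hence $J\le4\mathcal E(f)+2T(f^2\theta)$. Combine this with $\mathcal E(h)\le2\mathcal E(f)+2J$.

For the second, put $I=T(h^2dd^c\varrho)$. Since $T$ vanishes on $d(h^2d^c\varrho)$,
$$
I=-2T(h\,dh\wedge d^c\varrho)\le2\mathcal E(h)^{1/2}(\delta I)^{1/2}.
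$$
Hence $T(h^2\theta)\le I\le4\delta\mathcal E(h)$. This proves (5.2).

*Step 3: the partition.* By compactness, choose finitely many such functions $\chi_1,\dots,\chi_k$ so that the sets $\{\chi_j=1\}$ cover $Y_v$. Put
$$
S_j=\{\chi_j=1\}\setminus\bigcup_{i<j}\{\chi_i=1\}.
$$
Transport these sets to $X_v$ over a dense Zariski open set where $Y\to X$ is an isomorphism. Add the complement of that open set, which is $\mu$-null, to $S_1$.

Given $f_j$ as in the statement, put $h_j=f_j\chi_j$ and $\Phi=\sum h_j^2\le1$. By (5.2),
$$
\sum\mathcal E(h_j)\le C_2:=10C_1+4,\qquad T(\Phi\theta)\le4\delta C_2 .
$$
Pointwise Cauchy–Schwarz gives $d\Phi\wedge d^c\Phi\le4\Phi\sum dh_j\wedge d^ch_j$, so $\mathcal E(\Phi)\le4C_2$. By (5.1),
$$
\sum_j\int_{S_j}f_j^2\,d\mu\le\mu(\Phi)\le4L\delta C_2+2\varepsilon C_2^{1/2}.
$$
Choose first $\varepsilon$, which determines $L$, and then $\delta$, so that the right side is at most $\eta$. ∎

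## 6. Proof of Theorem A

**Proposition 6.1.** *For every $\psi\in\mathcal C$ and every probability measure $\sigma$ on $X_v$,*
$$
\inf_{\varphi\in\mathcal C,\ 0\le\varphi\le1}\Big[\big(c(\psi+\varphi)-c(\psi)\big)+\sigma(1-\varphi)\Big]=0 .
$$

*Proof.* Both summands are nonnegative. The infimum is continuous in $\psi$ and is unchanged when a constant is added to $\psi$. So fix $\varepsilon\in(0,1)$, and assume that $\psi$ is smooth with $c(\psi)=\varepsilon$. We use the objects of §§3–5 attached to $\psi$. In particular, $\mu(\psi)\le(2d+2)\varepsilon$.

Let $\tau\in(0,1)$, and take the partition of Lemma 5.1 for $\eta=\tau^2$. Choose $G_v$-stable compact sets $Z_j\subset S_j$ with $(\mu+\sigma)(X_v\setminus\bigcup Z_j)\le\tau$. For each $\xi\in\{0,1\}^k$, Urysohn's lemma and averaging give $\varphi_\xi\in\mathcal C$ with $0\le\varphi_\xi\le1$ and $\varphi_\xi=\xi_j$ on $Z_j$. Let $w_\xi$ be the function that Lemma 4.1 attaches to $\varphi_\xi$ and $\tau$.

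Let the $\xi_j$ be independent random variables, each equal to $0$ with probability $\varepsilon$. Write $\mathbb E$ for expectation, which is a finite sum. Put
$$
f_j=\mathbb E\big[(\xi_j-1+\varepsilon)\,w_\xi\big]\in\mathcal A .
$$
The variables $\xi_j-1+\varepsilon$ are orthogonal and have norm at most $1$. Bessel's inequality, applied pointwise and to the form $\mathcal E$, gives
$$
\sum f_j^2\le\mathbb E[w_\xi^2]\le1,\qquad\sum\mathcal E(f_j)\le\mathbb E[\mathcal E(w_\xi)]\le C_1 .
$$
By Lemma 5.1 and Cauchy–Schwarz, $\sum_j\int_{Z_j}|f_j|\,d\mu\le\tau$.

On $Z_j$ we have $(1-\xi_j)w_\xi=(w_\xi-\varphi_\xi)^+$, because $0\le w_\xi\le1$. Hence, $\mu$-almost everywhere on $Z_j$,
$$
\varepsilon\,\mathbb E[w_\xi]=f_j+\mathbb E\big[(w_\xi-\varphi_\xi)^+\big].
$$
Integrate over $Z_j$ and sum over $j$. This gives $\varepsilon(\mathbb E[\mu(w_\xi)]-\tau)\le3\tau$. The last estimate of Lemma 4.1 then yields
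$$
\mathbb E[c(\psi+\varphi_\xi)]\le(2d+2)\varepsilon+5\tau+3\tau/\varepsilon .
$$
Also $\mathbb E[\sigma(1-\varphi_\xi)]\le\varepsilon+\tau$. For small $\tau$, some $\varphi_\xi$ therefore makes the bracket in the statement at most $(2d+3)\varepsilon$. As $\varepsilon$ is arbitrary, the infimum is $0$. ∎

*Proof of Theorem A.* It remains to prove (5)⇒(1) and the last assertion. Assume $\kappa(\overline D)>0$, and let $\sigma$ be any probability measure on $X_v$. We construct $\nu\in\mathcal L$ that is singular with respect to $\sigma$.

Put $\psi_0=0$. Given $\psi_{k-1}$, use Proposition 6.1 to choose $\varphi_k\in\mathcal C$ with $0\le\varphi_k\le1$ and
$$
c(\psi_{k-1}+\varphi_k)\le c(\psi_{k-1})+4^{-k},\qquad\sigma(1-\varphi_k)\le4^{-k}.
$$
Set $\psi_k=\psi_{k-1}+2^{-k}\varphi_k$. By monotonicity, $c(\psi_k)\le c(\psi_{k-1})+4^{-k}$.

The $\psi_k$ increase uniformly to some $\psi_\infty\in\mathcal C$. By (F6), there is $\nu\in\mathcal L$ with $\nu(\psi_\infty)=c(\psi_\infty)$. For every $k\ge1$,
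$$
c(\psi_{k-1})+2^{-k}\nu(\varphi_k)\le\nu(\psi_k)\le\nu(\psi_\infty)=c(\psi_\infty)\le c(\psi_{k-1})+2\cdot4^{-k}.
$$
So $\nu(\varphi_k)\le2^{1-k}$. Both $\sum\nu(\varphi_k)$ and $\sum\sigma(1-\varphi_k)$ are therefore finite. It follows that $\varphi_k\to0$ $\nu$-almost everywhere, while $\varphi_k\to1$ $\sigma$-almost everywhere. Thus $\nu\perp\sigma$, and (5) fails.

Finally, take a maximal family of pairwise singular elements of $\mathcal L$. If it were countable, we could apply the construction to a convex combination $\sigma$ of all its members with positive weights. The resulting $\nu$ would enlarge the family, a contradiction. ∎

## 7. Consequences and sharpness

*Proof of Corollary B.* The function $\varphi\mapsto\operatorname{ess}(\overline D+[\varphi])$ is concave and Lipschitz on the separable Banach space $\mathcal C$. By Mazur's theorem [P, Theorem 1.20], it is Gateaux differentiable on a dense $G_\delta$ set. At such a $\varphi$, (F6) shows that all limit measures of $\overline D+[\varphi]$ at $v$ agree on $\mathcal C$. They are $G_v$-invariant, so they coincide. This is condition (4), and Theorem A gives the other conditions. ∎

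*Proof of Corollary C.* (i) A semipositive approximation of $\overline D$ pulls back to one of $\pi^*\overline D$ on a suitable modification of $X'$. The minima are unchanged and the inradius does not decrease. Hence $\kappa(\pi^*\overline D)\le\kappa(\overline D)$, and Theorem A gives one direction. Conversely, any lift to $X'$ of a small generic sequence on $X$ is small and generic, and $\pi$ pushes orbit measures to orbit measures.

(ii) Normalize $\operatorname{ess}(\overline D_i)=0$. Let $(x_\ell)$ and $(y_m)$ be small generic sequences on $X_1$ and $X_2$. Enumerate the hypersurfaces $H_1,H_2,\dots$ of $X_1\times X_2$. Each contains $\{x_\ell\}\times X_2$ for only finitely many $\ell$. Choose $m(\ell)\ge\ell$ so that $(x_\ell,y_{m(\ell)})$ avoids every $H_i$ with $i\le\ell$ that does not contain this fiber.

The resulting sequence is generic and its height tends to $0$. Generic sequences project to generic sequences, so the essential minimum on the product is $0$. Thus every small generic sequence on a factor lifts to one on the product. Equidistribution therefore descends to the factors.

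Conversely, suppose both $\overline D_i$ equidistribute, and let $\varepsilon>0$. By Theorem A there are semipositive approximations $\overline Q_i$ with $-\operatorname{abs}(\overline Q_i)\le\varepsilon\,r(Q_i;D_i)$. Since $\overline D_i\ge0$, the divisor $t\overline Q_i$ is also a semipositive approximation for $0<t\le1$. So we may assume that both inradii equal the same number $r$. Then $p_1^*\overline Q_1+p_2^*\overline Q_2$ is a semipositive approximation on the product, with inradius at least $r$ and absolute minimum at least $-2\varepsilon r$. Hence $\kappa=0$ on the product.

(iii) By [BS, Lemma 6.18, Proposition 8.2 and Lemma A.4], none of which assumes semipositivity, the global roof function is wide exactly when $\kappa(\overline D)=0$. Apply Theorem A. ∎

**Example 7.1 (a finite place does not suffice).** Let $X=\mathbb P^1_{\mathbb Q}$, let $D$ be the point at infinity, and fix a prime $p$. The Berkovich line over $\mathbb Q_p$ is metrizable. So there is a continuous Galois-invariant function $\varphi\ge0$ on $X_p$ that vanishes exactly at the Gauss point. Take the Green functions
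$$
g_\infty=\log^+|z/2|,\qquad g_p=\log^+|z|_p+\varphi,\qquad g_{p'}=\log^+|z|_{p'}\quad(p'\ne p).
$$
The height is nonnegative. Let $\zeta_n$ be a primitive $n$-th root of unity. The $p$-adic orbits of $\zeta_n$ converge to the Dirac mass at the Gauss point, and so do those of $1+\zeta_n$. Both sequences consist of algebraic integers whose complex conjugates lie in $|z|\le2$, so their heights tend to $0$.

Thus $\operatorname{ess}(\overline D)=0$ and both sequences are small. Their complex limit measures differ, so conditions (1)–(5) fail. On the other hand, along any small sequence the average of $\varphi$ over the orbit tends to $0$. Hence $\overline D$ equidistributes at $p$.

## References

Numbered references to [BS] follow the revised version in which "Notation and conventions" is Section 2.

* [B] F. Ballaÿ, *Successive minima and asymptotic slopes in Arakelov geometry*, Compos. Math. 157 (2021).
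* [BS] F. Ballaÿ, M. Sombra, *Approximation of adelic divisors and equidistribution of small points*, arXiv:2407.14978.
* [BMQS] J. I. Burgos Gil, R. Menares, B. Qu, M. Sombra, *Closing the gap around the essential minimum of height functions with linear programming*, arXiv:2601.18978.
* [BPRS] J. I. Burgos Gil, P. Philippon, J. Rivera-Letelier, M. Sombra, *The distribution of Galois orbits of points of small height in toric varieties*, Amer. J. Math. 141 (2019).
* [C1] H. Chen, *Arithmetic Fujita approximation*, Ann. Sci. Éc. Norm. Supér. 43 (2010).
* [C2] H. Chen, *Differentiability of the arithmetic volume function*, J. Lond. Math. Soc. 84 (2011).
* [FO] M. Fukushima, M. Okada, *On Dirichlet forms for plurisubharmonic functions*, Acta Math. 159 (1987).
* [K] L. Kühne, *Points of small height on semiabelian varieties*, J. Eur. Math. Soc. 24 (2022).
* [M] A. Moriwaki, *Adelic divisors on arithmetic varieties*, Mem. Amer. Math. Soc. 242 (2016).
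* [P] R. R. Phelps, *Convex functions, monotone operators and differentiability*, 2nd ed., Lecture Notes in Math. 1364.
* [QYa] B. Qu, C. Yang, *Limit distribution of algebraic integral points on curves*, arXiv:2609.39505.
* [QYi] B. Qu, H. Yin, *Arithmetic Demailly approximation theorem*, Adv. Math. (2024).
* [S] M. Szachniewicz, *Existential closedness of $\overline{\mathbb Q}$ as a globally valued field via Arakelov geometry*, preprint (2023).
* [SUZ] L. Szpiro, E. Ullmo, S. Zhang, *Équirépartition des petits points*, Invent. Math. 127 (1997).
* [X] W. Xue, *Equidistribution for semiabelian varieties over number fields*, arXiv:2608.08262.
* [Y1] X. Yuan, *Big line bundles over arithmetic varieties*, Invent. Math. 173 (2008).
* [Y2] X. Yuan, *On volumes of arithmetic line bundles*, Compos. Math. 145 (2009).
* [YZ] X. Yuan, S. Zhang, *The arithmetic Hodge index theorem for adelic line bundles*, Math. Ann. 367 (2017).
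* [Z] S. Zhang, *Positive line bundles on arithmetic varieties*, J. Amer. Math. Soc. 8 (1995).
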